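\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{conj}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Remark}{\medskip\noindent{\bf Remark.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{On the Gaussian core model and other positive definite
potentials at high density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We apply the Brydges--Federbush tree graph identity to a density dependent
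decomposition of the pair potential, and obtain a convergent high density
expansion for a class of repulsive positive definite interactions which includes
the Gaussian core model. In every dimension and at every temperature, these gases
have a unique Gibbs measure, exponential clustering and an analytic pressure at
all large activities. Above a certain temperature they have no phase transition
at any activity. This establishes the high density fluid phase predicted by
Stillinger in 1976.
\end{abstract}

\section{Introduction}

The rigorous theory of classical fluids in the continuum is, with few exceptions,
a theory of low densities. It began in the early sixties, when Groeneveld
\cite{Gr}, Penrose \cite{Pe1} and Ruelle (see \cite{Ru}) proved that the Mayer
series converges at small activity. Direct estimates of its coefficients came
afterwards, with the tree graph identities of Penrose \cite{Pe2} and of Brydges
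and Federbush \cite{BF1}. For a long time the second identity was used only for
absolutely summable potentials. Morais, Procacci and Scoppola \cite{MPS} widened
its scope by applying it to a decomposition of the potential. One piece has a
good sign, the other is summable, and only the summable piece has to be stable.
To produce such a piece they compensate the attractive tail by a positive definite
function of compact support. Their bound on the radius of convergence has since
been improved by Procacci and Yuhjtman \cite{PY}.

For repulsive potentials one can go beyond the disc of convergence. Michelen and
Perkins \cite{MP} gained a factor $e^2$ along the positive axis. Kondratiev, Kuna
and Ohlerich \cite{KKO} proved a spectral gap for the birth and death dynamics
under a positivity condition on the function $1-e^{-\beta v}$. Very recently
G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJ} built on this
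to prove uniqueness and analyticity below a spectral threshold, and they exhibited
potentials for which the threshold is infinite. Each of these criteria, when it
applies at one activity, applies at all smaller ones.

Some fluids are believed to behave in a way that no criterion of this form can
detect. The best known is the Gaussian core model, $v(x)=e^{-|x|^2}$, a standard
effective description of polymer coils in solution \cite{LBH}. It was introduced
in 1976 by Stillinger \cite{St}, who predicted that its melting temperature has a
maximum and tends to zero at high density. At a low fixed temperature the gas
should thus freeze under compression and then {\it melt again}, remaining fluid at
all higher densities. This picture is well supported by approximate theories and
by simulations \cite{Lang,PSG,IM}. Likos, Lang, Watzlawek and L\"owen \cite{Likos}
traced it to the positivity of the Fourier transform of $v$.

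To our knowledge, neither the high density fluid nor the existence of a highest
freezing temperature has been proved. Positive definiteness of $1-e^{-\beta v}$,
which would give all activities, fails for the Gaussian potential at every
$\beta$. (This function is entire and bounded on the imaginary axis, which is
impossible for a non-constant positive definite function.) The Kac limit
\cite{LP,GP} does describe high densities, but it sends $\beta$ to zero with
$\beta\rho$ fixed, where $\rho$ is the density. At fixed temperature $\beta\rho$
diverges, and the interaction of two nearby particles is not small.

In this paper we prove both predictions. We start from the idea of \cite{MPS} that
the potential should be decomposed before the tree graph identity is used, and we
let the decomposition depend on the density and on the boundary condition. We write
$\beta v=\Gamma+Y$. The piece $\Gamma$ is positive definite, and it is designed so
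that its {\it screened} version $(\Gamma^{-1}+\rho)^{-1}$ has strictly finite
range. The remainder $Y$ is very small and has no definite sign. We make it stable
by leaving in it a tiny fraction of the original repulsion, and the tree graph
inequality of \cite{MPS} then controls it. What is left is an integral over a
Gaussian field with finite range of dependence, which is a polymer gas. A
percolation argument shows that every Gibbs measure produces boundary conditions
to which this expansion applies.

Several other tools are borrowed. Representing one part of a potential by a
Gaussian field, expanding the rest in a Mayer series, and sorting the fields
according to the wells of the cosine are ideas from the work of Brydges and
Federbush \cite{BF2} and Imbrie \cite{Im} on Debye screening in weakly coupled
Coulomb gases (see \cite{BL} for a recent proof of a fluid phase in the
two-dimensional plasma). The use of finite range covariances to factorize Gaussian
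integrals is familiar from the renormalization group \cite{BGM}.

\section{Notations and Results}

The letters $c,C$ denote positive constants which depend only on the dimension
$d\ge1$ and on the potential $v$, and which may change from line to line. We put
$\hat v(k)=\int e^{-ik\cdot x}v(x)dx$. A configuration is a locally finite counting
measure $\omega=\sum_i\delta_{x_i}$ on $\R^d$. For a signed measure $\sigma$ we
write $\sigma(g)=\int g\,d\sigma$, we denote by $\sigma_\La$ its restriction to
$\La$, and we put $\langle\sigma,K\sigma\rangle=\iint K(x,y)\sigma(dx)\sigma(dy)$,
the diagonal being included. A potential $v$ is identified with the kernel
$v(x-y)$ and with the corresponding operator. A density is identified with a
measure or with a multiplication operator, according to the context.

\subsection{Soft particles in the grand canonical ensemble}

\begin{defi}\label{soft}
An even function $v:\R^d\to[0,\infty)$, not identically zero, is called a soft
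potential if it is smooth and there are $a>0$ and $s\ge0$ such that
\begin{equation}\label{H1}
|\partial^\alpha v(x)|\le C_\alpha e^{-2a|x|}\qquad\text{for every multi-index }\alpha,
\end{equation}
\begin{equation}\label{H2}
\re\hat v(k+iq)\ge0\qquad\text{for all }k,q\in\R^d\text{ with }|q|\le a(1+|k|)^{-s}.
\end{equation}
\end{defi}

Condition (\ref{H2}) is a quantitative form of positive definiteness. The Gaussian
potential is soft with $a=s=1$, because the argument of $\hat v(k+iq)$ is
$-k\cdot q/2$. Positive linear combinations of soft potentials are soft. A soft
potential has $v(0)>0$, so that there are $c_0>0$ and $0<\ell_0\le1$ with
\begin{equation}\label{core}
v(x)\ge c_0\qquad\text{for }|x|\le\ell_0 .
\end{equation}

Let $\beta>0$ be the inverse temperature and $z>0$ the activity. For a bounded set
$\La$ and a positive measure $\eta$ on $\La^c$ the partition function is
\[
\Xi^\eta_\La=\sum_{n\ge0}\frac{z^n}{n!}\int_{\La^n}
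\exp\Big\{-\beta\sum_{i<j}v(x_i-x_j)-\beta\sum_i(v*\eta)(x_i)\Big\}\,dx_1\cdots dx_n ,
\]
and $\mu^\eta_\La$ is the corresponding probability measure. A {\it Gibbs measure}
is a probability measure $\mu$ on configurations under which, for every bounded
$\La$, the conditional law of $\omega_\La$ given $\omega_{\La^c}=\eta$ is
$\mu_\La^\eta$. No growth condition is imposed. Gibbs measures exist \cite{Ru2},
and their correlation functions are bounded by $z^n$ since $v\ge0$. The truncated
correlation functions $\rho_n^T$ are defined, for small $f$ of compact support, by
\begin{equation}\label{trunc}
\log\mu\Big(\prod_i(1+f(x_i))\Big)=\sum_{n\ge1}\frac1{n!}\int
\rho^T_n(x_1,\dots,x_n)f(x_1)\cdots f(x_n)\,dx_1\cdots dx_n .
\end{equation}
The pressure is $p(\beta,z)=\lim(\beta\vol\La)^{-1}\log\Xi^0_\La$, the limit being
taken along cubes. At low density the following result is classical
\cite{Gr,Pe1,Ru,Ru2}.

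\begin{teo}[Groeneveld--Penrose--Ruelle]\label{low}
If $v$ is soft and $z\beta\hat v(0)<1/e$, then the Gibbs measure is unique and
the pressure is analytic at $(\beta,z)$.
\end{teo}

In this language the prediction of \cite{St,Lang,Likos} reads as follows.

\begin{conj}\label{conj}
For the Gaussian core model the conclusions of Theorem \ref{low} hold (a) for
every $\beta$, at all sufficiently large $z$, and (b) for all sufficiently small
$\beta$, at every $z$.
\end{conj}

\subsection{Results}

We parametrize the activity by the mean field density $\rho=\rho(\beta,z)$, the
unique positive solution of
\begin{equation}\label{rho}
z\,e^{\beta v(0)/2}=\rho\,e^{\beta\hat v(0)\rho}.
\end{equation}
Throughout the paper $\kappa=1/(500d^2)$.

\begin{teo}\label{main}
Let $v$ be soft. There is $\rho_0=\rho_0(v)\ge1$ such that the following holds
whenever $\rho\ge\rho_0$ and $0<\beta\le\rho^\kappa$.
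\begin{itemize}
\item[(i)] There is exactly one Gibbs measure. In particular it is translation
invariant, and it is rotation invariant if $v$ is.
\item[(ii)] There are $C_1,m_1>0$, depending on $\beta$ and $z$, such that for all
$n$ and almost all $x_1,\dots,x_n$
\[
|\rho^T_n(x_1,\dots,x_n)|\le n!\,C_1^n\,e^{-m_1L(x_1,\dots,x_n)},
\]
where $L$ is the length of the shortest connected network containing the points.
\end{itemize}
\end{teo}

\begin{teo}\label{press}
Under the same hypotheses the pressure is jointly analytic at $(\beta,z)$, and
\begin{equation}\label{rpa}
\Big|\beta p-\rho-\frac{\beta\hat v(0)}2\rho^2
+\frac12\int\log\big(1+\beta\rho\,\hat v(k)\big)\frac{dk}{(2\pi)^d}\Big|
\le C\rho^{-1/9}.
\end{equation}
Both statements remain true if the Boltzmann factor is multiplied by
$\prod_{i<j}e^{-\Phi(x_i-x_j)}$, where $\Phi$ is even and
\begin{equation}\label{Phi}
\Phi:\R^d\to[0,+\infty],\qquad \Phi(x)=0\ \text{ for }|x|\ge1,\qquad
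\int(1-e^{-\Phi})\le\rho^{-10}.
\end{equation}
\end{teo}

\begin{cor}\label{cor}
Conjecture \ref{conj} is true in every dimension, and for every soft potential.
\end{cor}

\Proof For fixed $\beta$ we have $\rho\to\infty$ as $z\to\infty$, which gives (a).
Let $\beta\le1$. If $\rho\ge\rho_0$, Theorems \ref{main} and \ref{press} apply. If
$\rho<\rho_0$, then $z\le\rho_0e^{\hat v(0)\rho_0}$, and Theorem \ref{low} applies
as soon as $\beta$ is below a constant. \qed

\Remark Formula (\ref{rpa}) is the random phase approximation, whose accuracy for
this model was observed in \cite{Lang,LBH}. The derivative of
$\rho+\frac12\beta\hat v(0)\rho^2$ with respect to $\log z$ is exactly $\rho$, and
the integral is $O(\rho^\epsilon)$ for every $\epsilon>0$. Since $p$ is convex in
$\log z$, the true density is $\rho(1+o(1))$ when, say, $\beta\le\rho^\kappa/2$.
Condition (\ref{Phi}) allows a small hard core, so the analyticity does not depend
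on the particles being able to overlap completely.

\Remark We do not prove that a crystal exists at intermediate densities. Also,
Theorem \ref{main} bounds the freezing temperature only by $\rho^{-\kappa}$, whereas
in three dimensions it is expected to decay like $\exp(-c\rho^{2/3})$ \cite{St,IM}.
We have not tried to optimize $\kappa$. Positive definite potentials which are not
soft in the sense of Definition \ref{soft} are not covered.

\medskip
Section \ref{S3} contains the tree graph inequality and the decomposition of the
potential (Proposition \ref{dec}). The expansion is constructed in Section
\ref{S4}, and boundary conditions are studied in Section \ref{S5}. Theorems
\ref{main} and \ref{press} are proved in Section \ref{S6}, and Proposition
\ref{dec} in the appendix.

\section{Tree graph inequality and decomposition of the potential}\label{S3}

\subsection{The tree graph inequality}

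The following lemma is Theorem 7 of \cite{MPS}, except that the stable part may be
complex. We include the short proof. Below $g$ runs over the connected graphs and
$T$ over the trees with vertex set $[n]=\{1,\dots,n\}$.

\begin{lem}\label{tree}
Let $V_{ij}=\Phi_{ij}+U_{ij}$ with $\Phi_{ij}\in[0,+\infty]$ and
$U_{ij}\in\mathbb C$. Suppose that $\sum_{\{i,j\}\subset I}\re U_{ij}\ge-b|I|$ for
all $I\subset[n]$. Then
\[
\Big|\sum_g\prod_{\{i,j\}\in g}(e^{-V_{ij}}-1)\Big|
\le e^{nb}\sum_T\prod_{\{i,j\}\in T}\big(1-e^{-\Phi_{ij}}+|U_{ij}|\big).
\]
\end{lem}

\Proof By continuity we may take $\Phi$ finite. In the form given in \cite{BK,AR},
the tree graph identity says that the sum over $g$ equals
\[
\sum_T\prod_{\{i,j\}\in T}(-V_{ij})\int_{[0,1]^T}d\theta\;
e^{-\sum_{i<j}\theta^T_{ij}V_{ij}},
\]
where $\theta^T_{ij}$ is the least parameter on the path of $T$ from $i$ to $j$.
For each $y\in(0,1)$ the relation $\theta^T_{ij}>y$ defines a partition of $[n]$.
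Using stability in each class and integrating over $y$, we get
$\sum\theta^T_{ij}\re U_{ij}\ge-nb$. Now discard the terms
$\theta_{ij}^T\Phi_{ij}\ge0$ with $\{i,j\}\notin T$. The integral factorizes, and
$\int_0^1(\Phi+|U|)e^{-\theta\Phi}d\theta\le1-e^{-\Phi}+|U|$. \qed

\subsection{The screened potential}

From now on $\rho$ is large, $0<\beta\le\rho^\kappa$, and
\[
w=\beta v,\qquad m=\rho^{-\kappa},\qquad R=\rho^{2\kappa},\qquad A=1-\nabla^2 .
\]
A quantity is {\it negligible} if it is $O(\rho^{-j})$ for every $j$, uniformly in
$\beta$ and in all other data. For instance $e^{-cmR}$ is negligible.

A {\it block} $\D$ is a half-open cube of the grid $R\mathbb Z^d$. The sup-distance
of two blocks in grid units is $|\D-\D'|$, and blocks at distance one are adjacent.
If $X$ is a set of blocks, $|X|$ is their number. At most $C^n$ connected sets of
$n$ blocks contain a given block. A {\it region} is a finite union of blocks.

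\begin{defi}
A profile on a region $\La$ is a measurable function $r$ with $\rho/2\le r\le2\rho$
on $\La$ and $r=0$ outside $\La$. A sequence of profiles is exhausting if it
converges to the constant $\rho$ at every point of $\R^d$.
\end{defi}

Interlacing two exhausting sequences gives an exhausting sequence. Hence a quantity
which converges along all of them has the same limit along all of them.

For a bounded function $r\ge0$ of compact support, the screened potential is the
positive operator
\begin{equation}\label{G}
G_r=w^{1/2}(1+w^{1/2}rw^{1/2})^{-1}w^{1/2}
=w-w\sqrt r\,(1+\sqrt r\,w\sqrt r)^{-1}\sqrt r\,w .
\end{equation}
It satisfies
\begin{equation}\label{res}
G_r=w-wrG_r=w-G_rrw,\qquad G_r-G_{r'}=G_r(r'-r)G_{r'} .
\end{equation}
In particular, if $u=G_r(x,\cdot)$ and $\sigma=\delta_x-ru$, then
\begin{equation}\label{energy}
u=w*\sigma,\qquad G_r(x,x)=\langle\sigma,w\sigma\rangle+\int ru^2 .
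\end{equation}
We write $G_\La$ for $G_r$ with $r=\rho\one_\La$.

\begin{lem}\label{screen}
(a) If $\int_Qr\le\rho^2$ for every unit cube $Q$, then
\begin{equation}\label{decay}
|\partial_x^\alpha\partial_y^{\alpha'}G_r(x,y)|
\le C_{\alpha\alpha'}\,\beta\rho^3e^{-4m|x-y|}.
\end{equation}
(b) If $r$ is a profile on $\La$ and $x,y\in\La$, then
\begin{equation}\label{diag}
|G_r(x,y)|\le\rho^{\kappa-1},\qquad \rho\int_\La|G_r(x,y')|\,dy'\le R^{d+1}.
\end{equation}
\end{lem}

\Proof (a) We use the method of Combes and Thomas \cite{CT}. Let $|q|\le4m$ and
$w_q(x)=e^{q\cdot x}w(x)$, so that $\hat w_q(k)=\hat w(k+iq)$. If
$|k|\le\rho^{\kappa/(2s+2)}$, then $\re\hat w_q(k)\ge0$ by (\ref{H2}). For larger
$k$, the rapid decay implied by (\ref{H1}) gives
$|\hat w_q(k)|\le\rho^{-3}(1+k^2)^{-d}$. Thus $\re w_q\ge-\rho^{-3}A^{-d}$ as
operators. The kernel of $A^{-d}$ is bounded and decays exponentially, so
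$\|\sqrt rA^{-d}\sqrt r\|\le C\rho^2$ by Schur's test. Therefore
$1+\sqrt r\,w_q\sqrt r$ has real part at least $1/2$, and its inverse has norm at
most $2$.

Differentiate the last expression in (\ref{G}) and multiply it by
$e^{q\cdot(x-y)}$. The middle factor becomes $(1+\sqrt r\,w_q\sqrt r)^{-1}$, and it
stands between two functions of squared $L^2$ norm at most $C\beta^2\rho^2$. The
result is bounded by $C\beta+C\beta^2\rho^2$. Now take $q=4m(x-y)/|x-y|$.

(b) Let $Q\subset\overline\La$ be a unit cube containing $x$. For $j>d/2$ we have
the interpolation inequality
\begin{equation}\label{GN}
\|u\|_{L^\infty(Q)}\le C_j\|u\|_{L^2(Q)}^{1-d/(2j)}\|u\|_{H^j(Q)}^{d/(2j)} .
\end{equation}
Apply it to $u=G_r(x,\cdot)$. By (\ref{energy}),
$\|u\|^2_{L^2(Q)}\le2G_r(x,x)/\rho$ and
$\|u\|_{H^j}^2\le C_j\beta\langle\sigma,w\sigma\rangle\le C_j\beta G_r(x,x)$.
Since $u(x)=G_r(x,x)$, we get $G_r(x,x)\le C_j\rho^{-1}(\rho\beta)^{d/(2j)}$. This
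is at most $\rho^{\kappa-1}$ if $j>2d/\kappa$. The first bound follows because
$G_r$ is a positive operator. For the second, use the first one when
$|x-y'|\le R$ and (\ref{decay}) otherwise. \qed

\subsection{The decomposition}

\begin{pro}\label{dec}
To every profile $r$ on a region $\La$ one can associate a decomposition
$w=\Gamma+Y$ into real continuous symmetric kernels with the following properties.
\begin{itemize}
\item[(a)] $0\le\Gamma\le C\beta A^{-8d}$ as operators.
\item[(b)] The kernel of $D=(1+\Gamma r)^{-1}\Gamma$ vanishes for $|x-y|\ge R$, and
$D(x,x)\le2\rho^{\kappa-1}$ on $\La$.
\item[(c)] $Y=\rho^{-10}w-Y'$, where $Y'$ is a positive operator and
$|Y'(x,y)|\le\beta\rho^{-15}e^{-m|x-y|}$.
\item[(d)] If $t\in\mathbb C$ and $|t|\le\beta\rho^{-10}/2$, then $U=Y+tv$ satisfies
\[
|U(x,y)|\le\rho^{-9}e^{-m|x-y|},\qquad
\sum_{1\le i<j\le n}\re U(x_i,x_j)\ge-n\quad\text{for all }x_1,\dots,x_n .
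\]
\item[(e)] The kernels $D$ and $Y$ converge pointwise along every exhausting
sequence.
\end{itemize}
\end{pro}

The proof is in the appendix.

\section{The high density expansion}\label{S4}

Fix $\Phi$ as in (\ref{Phi}). For a complex function $f$ put
$\|f\|=\sup_\D\int_\D|f|$. With $\omega=\sum_{i=1}^n\delta_{x_i}$, define
\[
Z_r(f,t)=\sum_{n\ge0}\frac1{n!}\int\prod_{i=1}^nr(x_i)(1+f(x_i))\;
e^{-\frac12\langle\omega-r,w(\omega-r)\rangle}\,
e^{-\sum_{i<j}(tv+\Phi)(x_i-x_j)}\,dx_1\cdots dx_n .
\]

\begin{teo}\label{exp}
Let $r$ be a profile on $\La$, and let $\|f\|\le\rho^{-8}$ and
$|t|\le\beta\rho^{-10}/2$. Then
\begin{equation}\label{expansion}
Z_r(f,t)=\frac{e^{\int r-\frac12\langle r,Yr\rangle}}
{\det(1+\sqrt r\,\Gamma\sqrt r)^{1/2}}\;\exp\sum_X\CC_X(f,t),
\qquad|\CC_X(f,t)|\le\rho^{-|X|/9}.
\end{equation}
The sum is over the finite connected sets $X$ of blocks which meet $\La$. Each
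$\CC_X$ is analytic in $(f,t)$, depends on $f$ only through its restriction to $X$,
and converges along every exhausting sequence.
\end{teo}

\subsection{A Gaussian estimate}

Let $\E_\Gamma$ and $\E_D$ denote expectation for centered Gaussian fields $\phi$
with covariances $\Gamma$ and $D$. By Proposition \ref{dec}(a) these fields belong
almost surely to $H^{6d}_{\rm loc}$. They are related by
\begin{equation}\label{tilt}
\E_\Gamma\big[e^{-\frac12\int r\phi^2}\,(\cdot)\big]
=\det(1+\sqrt r\,\Gamma\sqrt r)^{-1/2}\,\E_D[\,\cdot\,],
\end{equation}
and their Cameron--Martin norms by $\|\phi\|_D^2=\|\phi\|_\Gamma^2+\int r\phi^2$.
Put $N_\D=\|\phi\|_{H^{6d}(\D)}$. By Proposition \ref{dec}(a) we can fix
$\tau=c\rho^{-\kappa}\le1$ so that
\begin{equation}\label{tau}
4\tau\sum_\D N_\D^2\le\|\phi\|_\Gamma^2,
\qquad\text{and we have}\qquad \|\phi\|_\Gamma^2\ge c\rho^{-2}\|\phi\|^2_D .
\end{equation}

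We shall use a standard Gaussian bound. Let $\Psi$ be the sum of an affine function
and of $\frac12\mathcal Q$, where $\mathcal Q$ is a quadratic form with
$0\le\mathcal Q(\phi)\le(1-c\rho^{-2})\|\phi\|_D^2$. Then
\begin{equation}\label{gauss}
\E_D\,e^{\Psi}\le\exp\Big\{C\log\rho\;\E_D\mathcal Q
+\sup_\phi\big(\Psi(\phi)-\tfrac12\|\phi\|_D^2\big)\Big\}.
\end{equation}
Indeed, completing the square gives the supremum and the factor
$\det(1-\mathcal K)^{-1/2}$, where $\mathcal K$ represents $\mathcal Q$ on the
Cameron--Martin space. The trace of $\mathcal K$ is $\E_D\mathcal Q$, and
$-\log(1-x)\le Cx\log\rho$ on its spectrum.

For each block define
\[
F_\D=\exp\int_\D r\,\big(e^{i\phi}-1-i\phi+\tfrac12\phi^2\big).
\]

\begin{lem}\label{key}
For every set $S$ of blocks of $\La$ we have
$\E_D\prod_{\D\in S}|F_\D-1|\le(2\rho^{-1/6})^{|S|}$.
\end{lem}

\Proof We have $|F_\D|=\exp\int_\D r(\frac12\phi^2-1+\cos\phi)\ge1$, so that
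$|F_\D-1|\le2|F_\D|$. Say that $\phi$ is {\it in the well} $n\in\mathbb Z$ on $\D$
if $|\phi-2\pi n|\le\rho^{-2/5}$ throughout $\D$. There are three cases.

{\it The well $0$.} The exponent of $F_\D$ is at most $R^d\rho^{-1/5}$ in modulus.
Since $R^d\le\rho^{1/250}$, we get $|F_\D-1|\le\rho^{-1/6}$.

{\it A well $n\ne0$.} Here $1-\cos\phi\ge\frac12(\phi-2\pi n)^2-\rho^{-8/5}$. Hence
$|F_\D|\le2e^{\Psi_{\D,n}}$, where
\[
\Psi_{\D,n}=\frac12\int_\D r\big(\phi^2-(\phi-2\pi n)^2\big)
\]
is an affine function of $\phi$.

{\it No well.} Put $N=\rho^{1/(100d)}$. We claim that
\begin{equation}\label{wild}
|F_\D|\le e^{-N}e^{\Psi_{\D,*}},\qquad
\Psi_{\D,*}=\frac12\int_\D r\phi^2+\tau N_\D^2 .
\end{equation}
If $N_\D>N$ this is clear, because $\tau N^2\ge N$. Let $N_\D\le N$. Since $\phi$ is
continuous and $\D$ is connected, there is a point of $\D$ where $\phi$ is at
distance more than $\rho^{-2/5}$ from $2\pi\mathbb Z$. At this point
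$g=\sin(\phi/2)$ has modulus at least $\rho^{-2/5}/\pi$. Let
$Q\subset\overline\D$ be a unit cube containing the point. By Sobolev's inequality
$\|\phi\|_{C^{5d}(Q)}\le CN$, and hence $\|g\|_{H^{5d}(Q)}\le CN^{5d}$. Inequality
(\ref{GN}) with $j=5d$ gives $\rho^{-2/5}\le C\|g\|_{L^2(Q)}^{9/10}N^{d/2}$, that
is, $\|g\|^2_{L^2(Q)}\ge c\rho^{-9/10}$. Therefore
$\int_\D r(1-\cos\phi)\ge c\rho^{1/10}\ge N$, which proves (\ref{wild}).

In all cases,
\[
|F_\D-1|\le\rho^{-1/6}+4\sum_{n\ne0}e^{\Psi_{\D,n}}+2e^{-N}e^{\Psi_{\D,*}} .
\]
Expand the product over $S$. Each term contains the exponential of
\[
\Psi=\sum_{\D\in S_1}\Psi_{\D,n_\D}+\sum_{\D\in S_2}\Psi_{\D,*},
\]
with $S_1$ and $S_2$ disjoint. The quadratic part is
$\mathcal Q=\sum_{S_2}(\int_\D r\phi^2+2\tau N_\D^2)$. By (\ref{tau}),
$\mathcal Q\le\|\phi\|_D^2-\frac12\|\phi\|_\Gamma^2$, so (\ref{gauss}) applies. By
Proposition \ref{dec}(a),(b) and $D\le\Gamma$ we have
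$\E_D\mathcal Q\le C\rho^\kappa R^d|S_2|$. Using (\ref{tau}) again,
\[
\Psi-\tfrac12\|\phi\|_D^2\le-\tau\int\phi^2
-\frac\rho4\sum_{\D\in S_1}\int_\D(\phi-2\pi n_\D)^2
\le-2\pi^2\tau R^d\sum_{\D\in S_1}n_\D^2 ,
\]
because $x^2+(x-y)^2\ge y^2/2$. Thus
$\E_De^\Psi\le\exp\{R^{d+1}|S_2|-2\pi^2\tau R^d\sum_{S_1}n_\D^2\}$, and
\[
\E_D\prod_{\D\in S}|F_\D-1|\le\Big(\rho^{-1/6}
+4\sum_{n\ne0}e^{-2\pi^2\tau R^dn^2}+2e^{R^{d+1}-N}\Big)^{|S|}.
\]
The last two terms are negligible, since $\tau R^d\ge c\rho^\kappa$ and
$R^{d+1}\le\rho^{1/(125d)}$. \qed

\subsection{Proof of Theorem \ref{exp}}

{\it 1. The Gaussian representation.} Insert $w=\Gamma+Y$ in $Z_r$. The first piece
gives
$e^{-\frac12\langle\omega-r,\Gamma(\omega-r)\rangle}=\E_\Gamma e^{i(\omega-r)(\phi)}$.
The second gives a constant, a one-body term and a pair term. With $U=Y+tv$ and
\[
\lambda(x)=r(x)(1+f(x))\,e^{(Yr)(x)-Y(x,x)/2},
\]
we obtain
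\[
Z_r=e^{-\frac12\langle r,Yr\rangle}\,\E_\Gamma\Big[e^{-i\int r\phi}
\sum_{n\ge0}\frac1{n!}\int\prod_{j}\lambda(x_j)e^{i\phi(x_j)}\,
e^{-\sum_{i<j}(U+\Phi)(x_i,x_j)}\,dx_1\cdots dx_n\Big].
\]
The stability of $U$ justifies the exchange of sum and expectation. By Proposition
\ref{dec}(d) we have $|Yr|\le\rho^{-7}$, and therefore
\begin{equation}\label{lambda}
\int_\D|\lambda|\le\rho^2,\qquad\int_\D|\lambda-r|\le\rho^{-5}.
\end{equation}

{\it 2. The Mayer series of the remainder.} The sum over $n$ is the partition
function of a gas with pair potential $U+\Phi$ and activity $\lambda e^{i\phi}$.
Let $\varphi_n$ be the sum over connected graphs for this potential. Assign to
$(x_1,\dots,x_n)$ a connected set $X(x_1,\dots,x_n)$ of blocks which contains the
points and has the least possible cardinality. The choice is made by a fixed rule
that depends only on the occupied blocks. Put
\[
J_X=\one_{\{|X|=1\}}\int_X(\lambda-r)e^{i\phi}
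+\sum_{n\ge2}\frac1{n!}\int_{X(x_1,\dots,x_n)=X}\varphi_n\prod_j
\lambda(x_j)e^{i\phi(x_j)}\,dx_1\cdots dx_n .
\]
For every tree $T$ on $[n]$ we have
$|X(x_1,\dots,x_n)|\le1+\sum_{\{i,j\}\in T}(1+|x_i-x_j|/R)$. Since
$\rho^{1/R}\le e^{m/2}$, Proposition \ref{dec}(d), (\ref{Phi}) and (\ref{lambda})
give
\[
\sup_x\int|\lambda(y)|\big(1-e^{-\Phi(x-y)}+|U(x,y)|\big)\rho^{1+|x-y|/R}\,dy
\le C\rho^{-6}.
\]
Apply Lemma \ref{tree} with $b=1$. Integrate each of the $n^{n-2}$ trees from the
leaves to the root $x_1$, which lies in $X$. This yields
\[
\rho^{|X|}|J_X|\le\rho^{-4}
+|X|\rho^3\sum_{n\ge2}\frac{e^nn^{n-2}}{n!}(C\rho^{-6})^{n-1}\le C|X|\rho^{-3}.
\]
Hence $|J_X|\le\rho^{-|X|/2}$ for {\it every} real field $\phi$. Only finitely many
$J_X$ are non-zero. The Mayer series thus converges absolutely, and its sum is
$\int re^{i\phi}+\sum_XJ_X$. By (\ref{tilt}), $Z_r$ is the prefactor in
(\ref{expansion}) multiplied by
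\begin{equation}\label{rest}
\E_D\Big[\prod_\D F_\D\prod_Xe^{J_X}\Big].
\end{equation}

{\it 3. The polymer gas.} In (\ref{rest}) write $F_\D=1+(F_\D-1)$ and
$e^{J_X}=1+(e^{J_X}-1)$, and expand. Each term is indexed by a set $S$ of blocks and
a family $\mathcal L$ of connected sets. Distinct connected components of
$S\cup\bigcup\mathcal L$ are at distance at least $R$, so the fields on them are
independent by Proposition \ref{dec}(b). Thus (\ref{rest}) is the partition function
of a gas of connected sets $P$, no two of which overlap or are adjacent, with
weights
\[
K(P)=\sum_{S,\mathcal L:\ S\cup\bigcup\mathcal L=P}
\E_D\Big[\prod_{\D\in S}(F_\D-1)\prod_{X\in\mathcal L}(e^{J_X}-1)\Big].
\]
By Lemma \ref{key} each term is at most
$(2\rho^{-1/6})^{|S|}\prod_{\mathcal L}2\rho^{-|X|/2}$ in modulus. As
$|S|+\sum_{\mathcal L}|X|\ge|P|$, we can extract a factor $\rho^{-|P|/7}$ and then
sum freely:
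\[
|K(P)|\le\rho^{-|P|/7}\,2^{|P|}\exp\Big\{\sum_{X\subset P}2\rho^{-|X|/3}\Big\}
\le\rho^{-|P|/8}.
\]
It follows that $\sum_{P'}|K(P')|e^{|P'|}\rho^{|P'|/9}\le|P|$, the sum being over
the $P'$ incompatible with $P$. Under this condition, the theorem of Koteck\'y and
Preiss \cite{KP} states that the logarithm of the partition function is a sum over
clusters of terms analytic in the weights of their polymers. It also states that the
moduli of the terms incompatible with $P$, each multiplied by
$\prod\rho^{|P'|/9}$ over its polymers, add up to at most $|P|$. Let $\CC_X$ collect
the clusters whose union is $X$. Taking for $P$ a single block of $X$, we obtain
(\ref{expansion}), with the stated analyticity and locality.

{\it 4. Exhausting sequences.} It suffices to show that each $K(P)$ converges. By
Proposition \ref{dec}(e) and dominated convergence, each $J_X$ converges uniformly
in $\phi$, and each $F_\D$ converges uniformly on bounded sets of $C(\overline P)$.
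The laws of $\phi$ on $C(\overline P)$ converge weakly, since the covariances
converge and $\E_DN_\D^2$ is bounded. Finally
$|F_\D|\le\exp(\frac12\int_\D r\phi^2)$. By (\ref{tau}) and (\ref{gauss}), the
integrands are therefore bounded in $L^{1+c\rho^{-2}}$ along the sequence, and so
they are uniformly integrable. \qed

\section{Boundary conditions}\label{S5}

In this section $\Phi=0$. We write $\nu=\omega-\rho\,dx$, and for a boundary
condition $\eta$ on $\La^c$ we write $\nu_{\La^c}=\eta-\rho\one_{\La^c}dx$. We call
$\eta$ {\it tempered} if $\int e^{-m|y|}\eta(dy)<\infty$. Under a Gibbs measure this
holds almost surely, because the intensity is at most $z$. We fix
$\delta=R^{-d-2}$.

\subsection{The mean field equation}

Given a region $\La$ and a tempered $\eta$, consider the equation
\begin{equation}\label{mf}
r=\rho\,e^{-\psi}\one_\La,\qquad\psi=w*(r-\rho\one_\La)+w*\nu_{\La^c}.
\end{equation}
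Since $w\ge0$, its right hand side maps the set $0\le r\le\rho e^{\rho\hat w(0)}$
compactly into itself. A solution therefore exists by Schauder's theorem. If $r$ is
any solution, (\ref{rho}) shows that the Gibbs weight of
$\omega=\sum_{i=1}^n\delta_{x_i}$ in $\La$ is
\begin{equation}\label{weight}
z^ne^{-\sum_{i<j}w(x_i-x_j)-\omega(w*\eta)}
=e^{\frac12\langle r,wr\rangle}\prod_ir(x_i)\;
e^{-\frac12\langle\omega-r,w(\omega-r)\rangle}.
\end{equation}

\begin{defi}
A region $\La$ is good for $\eta$ if $|G_\La\nu_{\La^c}|\le\delta$ everywhere on
$\La$.
\end{defi}

\begin{lem}\label{mflem}
(a) Every solution of (\ref{mf}) satisfies $\int_Qr\le C\rho$ for all unit cubes
$Q$, and
\begin{equation}\label{psi}
|\psi(x)|\le\rho^4\int_{\La^c}e^{-4m|x-y|}\,|\nu_{\La^c}|(dy).
\end{equation}
(b) If $\La$ is good for $\eta$, then (\ref{mf}) has a solution which is a profile.
\end{lem}

\Proof (a) Let $M$ be the mass of $r$ in a cube of diameter $\ell_0$. By
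(\ref{core}), $r\le\rho\exp\{\beta(\rho\hat v(0)-c_0M)\}$ on this cube. So either
$c_0M\le\rho\hat v(0)$ or $M\le\rho$. Next, $r-\rho\one_\La=-\tilde r\psi$, where
\[
\tilde r=\rho\one_\La\int_0^1e^{-\theta\psi}d\theta\le\max(\rho,r).
\]
Thus $(1+w\tilde r)\psi=w*\nu_{\La^c}$. By (\ref{res}) this gives
$\psi=G_{\tilde r}\nu_{\La^c}$, and (\ref{psi}) follows from (\ref{decay}).

(b) By (\ref{res}), equation (\ref{mf}) is equivalent to
\[
\psi=G_\La\nu_{\La^c}+\rho\,G_\La\big[\one_\La(e^{-\psi}-1+\psi)\big].
\]
By (\ref{diag}) the right hand side maps the ball of radius $2\delta$ of
$L^\infty(\La)$ into itself, with Lipschitz constant at most
$4\delta R^{d+1}=4/R<1$. \qed

\subsection{Bad blocks do not percolate}

Let $B'_\D\subset B_\D$ be the unions of the blocks at distance at most one and at
most two from $\D$.

\begin{defi}
A block $\D'$ exposes $\D$ if $\omega(\D')>\rho^2(1+|\D-\D'|)^{d+1}$, and $\D$ is
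exposed if some block exposes it. The block $\D$ is irregular if there are a region
$\La'$ with $\D\subset\La'\subset B'_\D$ and a point $x\in\D$ such that
\[
\Big|\int_{B'_\D\setminus\La'}G_{\La'}(x,y)\,\nu(dy)\Big|>\frac\delta2 .
\]
A block is bad if it is exposed or irregular.
\end{defi}

Irregularity depends only on the configuration in $B'_\D$. If $\D$ is not exposed,
then $\omega(B_\D)\le\rho^3$. We shall also use the following observation several
times.
\begin{itemize}
\item[($*$)] Let $x\in B'_\D$, and let $E$ be a union of blocks, at distance at
least $R$ from $x$, none of which exposes $\D$. Then
$\int_Ee^{-4m|x-y|}|\nu|(dy)$ is negligible.
\end{itemize}

\begin{lem}\label{occ}
For every Gibbs measure and every $j\ge1$,
$\ \mu\big(\omega(\D)>j\rho^2\mid\omega_{\D^c}\big)\le e^{-j\rho^2/2}$.
\end{lem}

\Proof This is an elementary case of the superstability estimates of \cite{Ru2}.
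Let $Q$ be a cube of diameter at most $\ell_0$, and let $p_n$ be the conditional
probability of $\omega(Q)=n$ given $\omega_{Q^c}$. By $v\ge0$, (\ref{core}) and
(\ref{rho}),
\[
p_{n+1}\le p_n\,\frac{\rho\,e^{\beta(\rho\hat v(0)-c_0n)}}{n+1}\le e^{-2}p_n
\qquad\text{for }n\ge C\rho .
\]
Hence $\mu(e^{\omega(Q)}\mid\omega_{Q^c})\le e^{C\rho}$. Divide $\D$ into $CR^d$
such cubes and condition successively. This gives
$\mu(e^{\omega(\D)}\mid\omega_{\D^c})\le e^{C\rho R^d}$, and Markov's inequality
concludes the proof. \qed

\begin{lem}\label{irr}
Let $B=B_\D$, and let $\eta$ be a configuration outside $B$ in which no block
exposes $\D$. Then
$\mu_B^\eta(\D\text{ is irregular and not exposed})\le e^{-\sqrt\rho}$.
\end{lem}

\Proof Let $r$ solve (\ref{mf}) in $B$. By (\ref{psi}) and ($*$), $r-\rho$ is
negligible on $B'_\D$. By (\ref{weight}), $\mu_B^\eta$ is the Poisson process of
intensity $r$ reweighted by $e^{-\mathcal E}/\mathcal N$, where
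$\mathcal E=\frac12\langle\omega-r,w(\omega-r)\rangle$ and $\mathcal N$ is the
normalization.

We first bound $\mathcal N$ from below. Divide $B$ into cubes $Q_i$ of side $h$
comparable to $\rho^{-1/(2d+2)}$, and put $M_i=\int_{Q_i}r\le C\rho$. Consider the
event that every $Q_i$ contains exactly $\lfloor M_i\rfloor$ points. Each cube
satisfies this with Poisson probability at least $c(1+M_i)^{-1/2}\ge1/\rho$. Given
the event, the points are independent, and the mean of $2\mathcal E$ has two parts.
The first is the energy of the mean of $\omega-r$. This measure has total variation
at most one in each $Q_i$, so the first part is at most $C\beta h^{-2d}R^d$. The
second is a sum, over at most $C\rho R^d$ points, of terms
$w(0)-\E\,w(x-x')\le C\beta h^2$, where $x,x'$ are independent copies of the point.
By Jensen's inequality,
\begin{equation}\label{norm}
-\log\mathcal N\le CR^d\big(h^{-d}\log\rho+\beta h^{-2d}+\beta\rho h^2\big)
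\le R^{d+1}\rho^{1-1/(d+1)}.
\end{equation}

Now fix $\La'$ and $x$ as in the definition of irregularity. Let
$u=G_{\La'}(x,\cdot)=w*\sigma$ as in (\ref{energy}), and put
$W=(\omega_B-r)(u-u\one_{\La'})$. When $\omega(B)\le\rho^3$, the integral in that
definition differs from $W$ by a negligible amount, by (\ref{decay}). Since $w$ is
positive definite,
\[
\pm\theta\,(\omega_B-r)(u)\le\mathcal E+\tfrac12\theta^2\langle\sigma,w\sigma\rangle .
\]
Take $\theta=\delta\rho^{1-\kappa}/16$. Then $\theta|u|\le1$ on $\La'$ by
(\ref{diag}). The formula for Poisson exponential moments and (\ref{energy}) give
\[
\mu_B^\eta(e^{\pm\theta W})\le\mathcal N^{-1}
\exp\Big\{\frac{\theta^2}2\langle\sigma,w\sigma\rangle
+2\rho\theta^2\int_{\La'}u^2\Big\}
\le\mathcal N^{-1}e^{2\theta^2\rho^{\kappa-1}}.
\]
Consequently
\[
\mu_B^\eta(|W|>\delta/4)\le2\mathcal N^{-1}\exp\{-\rho^{1-(4d+9)\kappa}/128\}.
\]
Since $(6d+11)\kappa<1/(d+1)$, (\ref{norm}) shows that this is at most
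$e^{-\rho^{2/3}}$. When $\omega(B)\le\rho^3$, the integral in the definition is a
$\rho^7$-Lipschitz function of $x$, by (\ref{decay}). It is therefore enough to take
a union bound over the at most $2^{3^d}$ regions $\La'$ and over a
$\rho^{-10}$-net of points $x$. \qed

\begin{pro}\label{perc}
Under every Gibbs measure, almost surely all connected components of bad blocks are
finite.
\end{pro}

\Proof Let $S$ be a finite set of blocks, all exposed. Assign to each $\D\in S$ a
block $\pi(\D)$ which exposes it. For $\D'$ in the image of $\pi$, let $j$ be the
largest distance from $\D'$ of a block assigned to it. Then
\[
\omega(\D')>\rho^2(1+j)^{d+1}\ge2^{-d}\rho^2\sum_{\D:\,\pi(\D)=\D'}(1+|\D-\D'|).
\]
By Lemma \ref{occ} and successive conditioning, a given $\pi$ is possible with
probability at most $\prod_{\D\in S}\exp\{-2^{-d-1}\rho^2(1+|\D-\pi(\D)|)\}$.
Summing over $\pi$, we find
\begin{equation}\label{p1}
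\mu(\text{all blocks of $S$ are exposed})\le e^{-\rho|S|}.
\end{equation}

Next let $\D_1,\dots,\D_k$ have disjoint boxes $B_i=B_{\D_i}$. Let $I_i$ be the
event that $\D_i$ is irregular, and $\mathcal T$ the event that none of the $\D_i$
is exposed. The event $\mathcal T$ is an intersection of conditions on single
blocks. So $\mathcal T=\mathcal T'\cap\mathcal T''$, where $\mathcal T'$ concerns
the blocks of $B_1$ and $\mathcal T''$ the others. By Lemma \ref{occ},
$\mu(\mathcal T'\mid\omega_{B_1^c})\ge1/2$. Together with Lemma \ref{irr} this gives
\[
\mu\Big(\mathcal T\cap\bigcap_{i\ge1}I_i\Big)
\le e^{-\sqrt\rho}\,\mu\Big(\mathcal T''\cap\bigcap_{i\ge2}I_i\Big)
\le2e^{-\sqrt\rho}\,\mu\Big(\mathcal T\cap\bigcap_{i\ge2}I_i\Big).
\]
Repeating the argument in $B_2,\dots,B_k$, with the same $\mathcal T$, we obtain
\begin{equation}\label{p2}
\mu(\text{all $\D_i$ are irregular and not exposed})\le(2e^{-\sqrt\rho})^k .
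\end{equation}

A self-avoiding path of $n$ bad blocks contains either $n/2$ exposed blocks, or
$n/(2\cdot9^d)$ irregular unexposed blocks with disjoint boxes. At most $3^{dn}$
such paths start at a given block, and each has $2^n$ subsets. By (\ref{p1}) and
(\ref{p2}), the probability that one of the paths is bad tends to zero as
$n\to\infty$. \qed

\section{Proof of Theorems \ref{main} and \ref{press}}\label{S6}

\subsection{Proof of Theorem \ref{main}}

Let $\mu$ be a Gibbs measure. We first construct large good regions. Start from the
cube $\La=[-LR,LR)^d$, with $L\in\mathbb N$. As long as the current region $\La$ is
not good for $\omega_{\La^c}$, remove from it the first block (in a fixed order) on
which $|G_\La\nu_{\La^c}|$ exceeds $\delta$ somewhere. Call $\La_L$ the final
region, which may be empty. The procedure inspects $\omega$ only outside the
current region. Hence the event $\{\La_L=\La\}$ depends only on $\omega_{\La^c}$.

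Suppose that $\D$ is removed from the current region $\La$. We make two claims.

First, $\D$ is bad. Otherwise let $\La'=\La\cap B'_\D$ and $x\in\D$. By ($*$) and
(\ref{decay}), the contribution of the complement of $B'_\D$ to
$G_\La\nu_{\La^c}(x)$ is negligible. By (\ref{res}) and (\ref{decay}),
$G_\La(x,y)-G_{\La'}(x,y)$ is negligible uniformly in $y$. Since
$\omega(B'_\D)\le\rho^3$ and $\D$ is not irregular, we would have
$|G_\La\nu_{\La^c}(x)|\le\delta$, a contradiction.

Second, either $\D$ is adjacent to $\La^c$, or it is joined to $\La^c$ by a path of
bad blocks. Indeed, if it is not adjacent, then by ($*$) some block
$\D'\subset\La^c$ exposes it. This block also exposes every block which is no
farther from it than $\D$ is.

By induction, each removed block lies in a bad component which comes within distance
one of the complement of the initial cube. By Proposition \ref{perc}, almost surely
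every given block belongs to $\La_L$ for all large $L$. Let $r_L$ be the profile on
$\La_L$ provided by Lemma \ref{mflem}(b). By (\ref{psi}) and temperedness, the
sequence $(r_L)$ is almost surely exhausting.

Let $f$ have compact support, with $-1\le f\le0$ and $\|f\|\le\rho^{-8}$. Put
$\mathcal F=\prod_i(1+f(x_i))$, so that $0\le\mathcal F\le1$. If $\La_L$ contains
the support of $f$, then by (\ref{weight}) and Theorem \ref{exp}
\[
\mu\big(\mathcal F\mid\La_L,\omega_{\La_L^c}\big)=\frac{Z_{r_L}(f,0)}{Z_{r_L}(0,0)}
=\exp\sum_X\big(\CC_X(f,0)-\CC_X(0,0)\big).
\]
Only the sets $X$ which meet the support of $f$ contribute, and the series converges
uniformly in $L$. Let $\CC^\infty_X(f)$ be the limit of $\CC_X(f,0)$ along
exhausting sequences. It is deterministic and analytic in $f$, and it obeys the
bound in (\ref{expansion}). By bounded convergence,
\begin{equation}\label{laplace}
\mu(\mathcal F)=\exp\sum_X\big(\CC^\infty_X(f)-\CC_X^\infty(0)\big).
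\end{equation}
The right hand side does not depend on $\mu$. Take $f=e^{-\theta g}-1$, with
$g\ge0$ continuous and of compact support. Then (\ref{laplace}) determines
$\mu(e^{-\theta\omega(g)})$ for small $\theta>0$, and by analyticity for all
$\theta>0$. The Laplace functional determines $\mu$, and (i) follows.

For (ii), take $f=\sum_{i=1}^n\theta_i\one_{E_i}$, where $E_i$ is a subset of a
block $\D_i$. By analyticity, (\ref{laplace}) holds for complex $\theta_i$ with
$|\theta_i|<\rho^{-8}/(n\vol E_i)$. By (\ref{trunc}), the derivative
$\partial_{\theta_1}\cdots\partial_{\theta_n}$ of its logarithm at zero is the
integral of $\rho_n^T$ over $E_1\times\dots\times E_n$. Only the sets $X$ which
contain all the $\D_i$ contribute. Cauchy's estimate therefore gives, for almost all
$x_i\in\D_i$,
\[
|\rho_n^T(x_1,\dots,x_n)|\le(n\rho^8)^n\sum_{X\ni\D_1,\dots,\D_n}\rho^{-|X|/9}
\le C(n\rho^8)^n\rho^{-k/10},
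\]
where $k$ is the least cardinality of such a connected set. Since
$L(x_1,\dots,x_n)\le\sqrt d\,R\,(k+n)$, this proves (ii). \qed

\subsection{Proof of Theorem \ref{press}}

Let $\La$ be a cubic region and $\eta=\rho\one_{\La^c}dx$. Then $r=\rho\one_\La$
solves (\ref{mf}). Let $f=\zeta$ be a constant with $|\zeta|R^d\le\rho^{-8}$. By
(\ref{weight}), $e^{\frac12\langle r,wr\rangle}Z_r(\zeta,t)$ is the partition
function with activity $z(1+\zeta)$, pair potential $(\beta+t)v+\Phi$ and external
field $w*\eta\ge0$.

For real $\zeta$ and $t$, this field lowers the logarithm of the partition function
by at most $2z\int_\La w*\eta=o(\vol\La)$. This follows from Jensen's inequality,
because the density is at most $2z$. So the field does not affect the pressure. By
Theorem \ref{exp}, the functions $(\vol\La)^{-1}\log(Z_r(\zeta,t)/Z_r(0,0))$ are
analytic and uniformly bounded in a fixed polydisc. They converge at its real
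points, and by Vitali's theorem their limit is analytic.

Finally take $\zeta=t=0$ in (\ref{expansion}). Per unit volume, $\sum_X|\CC_X|$ and
$\langle r,Yr\rangle$ are at most $C\rho^{-1/9}$. By Proposition \ref{dec}(c), the
trace norm of $\rho\one_\La(\Gamma-w)\one_\La$ is at most $\rho^{-7}\vol\La$. We may
thus replace $\Gamma$ by $w$ in the logarithm of the determinant, at this cost. By
Szeg\H{o}'s limit theorem,
\[
\frac1{\vol\La}\log\det(1+\rho\one_\La w\one_\La)\ \longrightarrow\
\int\log(1+\rho\hat w(k))\frac{dk}{(2\pi)^d}.
\]
Since $\langle r,wr\rangle/\vol\La\to\rho^2\hat w(0)$, we obtain (\ref{rpa}). \qed

\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix: proof of Proposition \ref{dec}}

Let $w'=(1-\rho^{-10})w$, and let $G'$ be the operator (\ref{G}) built from $w'$ and
$r$. Lemma \ref{screen} applies to $G'$, with $\beta$ replaced by
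$(1-\rho^{-10})\beta$. We construct $D$ first, and then recover $\Gamma$ from it.

\medskip\noindent
{\it 1. Construction of $D$.} We need a continuous even function $\Theta$, supported
in the unit ball, with
\[
c(1+k^2)^{-8d}\le\hat\Theta(k)\le C(1+k^2)^{-8d}.
\]
We follow Fisher and Ruelle \cite{FR} and the appendix of \cite{MPS}. Multiply the
kernel of $A^{-8d}$ by $\chi_0*\chi_0$, where $\chi_0\ge0$ is smooth, even, non-zero
and supported in the ball of radius $1/2$. Up to a constant, $\hat\Theta$ is then
the convolution of $(1+k^2)^{-8d}$ with a non-negative Schwartz function, which
gives both bounds.

Let $\chi$ be smooth and even, equal to one for $|x|\le1/2$ and to zero for
$|x|\ge1$. Put $\epsilon=\beta\rho^{-20}$ and
\[
D(x,y)=G'(x,y)\,\chi\Big(\frac{x-y}R\Big)+\epsilon\,\Theta(x-y).
\]
This kernel vanishes for $|x-y|\ge R$, and $D(x,x)\le2\rho^{\kappa-1}$ on $\La$ by
(\ref{diag}).

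Let $G''$ be the part of $G'$ that has been cut off. By (\ref{decay}), its
derivatives of any fixed order are bounded by a negligible multiple of
$\beta e^{-2m|x-y|}$. By Schur's test, the norm of $A^{4d}G''A^{4d}$ is a negligible
multiple of $\beta$. Hence $\pm G''\le\epsilon\Theta$ as operators, and
$H=D-G'=\epsilon\Theta-G''$ satisfies
\begin{equation}\label{H}
0\le H\le C\epsilon A^{-8d},\qquad|H(x,y)|\le C\epsilon\,e^{-2m|x-y|}.
\end{equation}

\medskip\noindent
{\it 2. Construction of $\Gamma$.} Put
\[
M=r+rw'r,\qquad\tilde H=H\sum_{j\ge0}(MH)^j,\qquad
Y'=(1+w'r)\tilde H(1+rw'),\qquad\Gamma=w'+Y'.
\]
Then $Y=w-\Gamma=\rho^{-10}w-Y'$.

Let $\|K\|_m$ be the larger of $\sup_x\int e^{m|x-y|}|K(x,y)|dy$ and the same
quantity for the transpose. For a multiplication operator this is the sup norm. The
norm $\|\cdot\|_m$ is submultiplicative and dominates the operator norm. We have
\[
\|1+rw'\|_m\le\rho^2,\qquad\|M\|_m\le2\rho^3,\qquad\|H\|_m\le\rho^{-19},
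\]
so the series converges. Bounding one factor $H$ pointwise by (\ref{H}), we get
\[
|Y'(x,y)|\le C\epsilon\rho^4e^{-m|x-y|}\le\beta\rho^{-15}e^{-m|x-y|}.
\]
Moreover $\tilde H=H^{1/2}(1-H^{1/2}MH^{1/2})^{-1}H^{1/2}$, whence
$0\le\tilde H\le2H$. It follows that
\[
0\le Y'\le4H+4w'rHrw'\le C\epsilon A^{-8d}+C\epsilon\rho^2(w')^2\le C\beta A^{-8d}.
\]
Since also $0\le w'\le C\beta A^{-8d}$, this proves (a) and (c).

By (\ref{res}) we have $1-rG'=(1+rw')^{-1}$, and hence $(1+rw')(1-rD)=1-MH$. Using
$w'(1-rG')=G'$ and $\tilde H(1-MH)=H$, we find
\[
\Gamma(1-rD)=(G'-w'rH)+(1+w'r)H=D .
\]
Thus $\Gamma=(1+\Gamma r)D$, which completes the proof of (b).

\medskip\noindent
{\it 3. Stability and convergence.} The pointwise bound in (d) follows from (c) and
(\ref{H1}). Since $v\ge0$,
\[
\re U(x,y)\ge\beta\Big(\tfrac12\rho^{-10}v(x-y)-\rho^{-15}e^{-m|x-y|}\Big).
\]
Tile $\R^d$ by cubes $Q$ of diameter $\ell_0$, and let $n_Q$ be the number of points
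$x_i$ in $Q$. Summing over all ordered pairs, the diagonal included, we have
\[
\sum_{i,j}v(x_i-x_j)\ge c_0\sum_Qn_Q^2,\qquad
\sum_{i,j}e^{-m|x_i-x_j|}\le Cm^{-d}\sum_Qn_Q^2 .
\]
The first inequality comes from (\ref{core}), and the second from
$2n_Qn_{Q'}\le n_Q^2+n_{Q'}^2$. As $m^{-d}\le\rho$, we conclude that
$\sum_{i,j}\re U(x_i,x_j)\ge0$. Removing the diagonal terms, each of modulus at most
one, gives (d).

Finally let $(r_j)$ be an exhausting sequence. By (\ref{res}),
\[
G'_j(x,y)-G'_l(x,y)=\int G'_j(x,y')\,(r_l-r_j)(y')\,G'_l(y',y)\,dy'.
\]
By (\ref{decay}) and dominated convergence, this tends to zero as $j,l\to\infty$. So
$G'$, $D$ and $H$ converge pointwise. By dominated convergence in the series for
$Y'$, so does $Y$. This proves (e). \qed

\end{document}
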